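\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Sharp mean values with square-summable coefficients]{Large Values and Sharp Mean Values of Dirichlet Polynomials and Exponential Sums with Square-Summable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Large value estimates; Montgomery's conjectures; Szemer\'edi--Trotter bounds; Oscillatory integrals.}

\begin{abstract}
We show that for every $p\ge2$ and $N\le T\le N^{10/9}$,
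\[
\sup_{\sum|a_n|^2=1}\int_0^T\Big|\sum_{N<n\le 2N}a_nn^{it}\Big|^p\dd t
=N^{o(1)}\Big(N^{p/2}+T\big(NT^{-1/2}\big)^{p/2-1}\Big).
\]
In this range, Bourgain's counterexample to the original form of Montgomery's mean value conjecture is therefore extremal. The Lindel\"of hypothesis extends the range to $T\le N^{5/4}$.

The proof combines a Szemer\'edi--Trotter bound for arithmetic progressions with an uncertainty principle for sets that are sparse at the scale $T^{1/2}$. The unconditional argument uses no multiplicative structure, and it applies equally to the phases $n^\beta$ with $\beta\ne0,\frac12,1$.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the large values of Dirichlet polynomials, and of exponential sums with other curved phases, when only the $\ell^2$ norm of the coefficients is known. We consider
\begin{equation}\label{defD}
D(t)=\sum_{N<n\le 2N}a_n\,e\big(t\phi(n/N)\big),\qquad \sum_n|a_n|^2\le1,
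\end{equation}
where $\phi$ is real and smooth near $[1,2]$. We call $\phi$ \emph{admissible} if $\phi'\phi''\ne0$ on $[1,2]$ and the inverse function $h=\phi^{-1}$ satisfies
\begin{equation}\label{adm}
(1/h'')''\ne0\quad\text{on }\phi([1,2]).
\end{equation}
The powers $x^\beta$ with $\beta\ne0,\frac12,1$ are admissible. So is $\log x$, which gives Dirichlet polynomials after rescaling $t$ by $2\pi$. Our first result is the following.

\begin{theorem}[Large value estimate]\label{LV}
Let $\phi$ be admissible and $N\le T\le N^{3/2}$. Suppose that $|D(t)|\ge V$ at $R$ points of $[0,T]$ which are $1$-separated. Then
\[
R\le T^{o(1)}\big(NV^{-2}+NT^{\frac12}V^{-4}+T^{\frac76}V^{-\frac{17}6}\big).
\]
If $\phi=\log$ and the Lindel\"of hypothesis holds for $\zeta(s)$, then also
\[
R\le T^{o(1)}\big(NV^{-2}+NT^{\frac12}V^{-4}+TN^{\frac16}V^{-\frac{26}9}+T^{\frac{11}{12}}N^{\frac14}V^{-\frac{17}6}\big).
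\]
\end{theorem}

The Lindel\"of hypothesis follows from the Riemann hypothesis, a proof of which was announced by Alp\"oge \cite{Al} in November 2026; see also \cite{Liu}. We have not checked that work, so we display the hypothesis wherever it is used.

There are two classical estimates with which to compare Theorem \ref{LV}. Both hold whenever $\phi'\phi''\ne0$. The mean value theorem \cite{MV} gives
\begin{equation}\label{MVT}
\int_0^T|D(t)|^2\dd t\ll N+T,\qquad R\ll(N+T)V^{-2},
\end{equation}
and the method of Hal\'asz, Montgomery and Huxley \cite{Hux,Mo1} gives
\begin{equation}\label{HMH}
R\le T^{o(1)}\big(NV^{-2}+TNV^{-6}\big).
\end{equation}
The two bounds meet at $V=N^{1/4}$, where each gives $R\le T^{1+o(1)}N^{-1/2}$. In the more familiar normalisation $\sum|a_n|^2=N$, a value $N^\sigma$ corresponds to $V=N^{\sigma-1/2}$, so this is the barrier $\sigma=3/4$. The argument of Hal\'asz and Tur\'an \cite{HT} under the Lindel\"of hypothesis stops at the same point. At $V=N^{1/4}$, Theorem \ref{LV} and subdivision into intervals of length $N^{17/16}$ give
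\[
R\le T^{o(1)}\big(T^{1/2}+TN^{-17/32}\big)\qquad(T\ge N).
\]
Some condition such as \eqref{adm} is needed for this. If $\phi(x)=\sqrt x$ and $a_n$ is the normalised indicator function of the squares, then $|D(t)|\gg N^{1/4}$ at every multiple of $\sqrt N$, and the classical bound is attained (cf.\ \cite{Gu}).

Guth and Maynard \cite{GM} passed the barrier for Dirichlet polynomials with \emph{bounded} coefficients, improving on \eqref{MVT} for $\sigma>7/10$. Their additive energy estimate does not work with an $\ell^2$ bound alone. Cossaboom \cite{Co} recovered their theorem under an $\ell^q$ bound with $q\ge8/3$, and obtained variants for $q>2$. De Faveri and Pandey \cite{dFP} went beyond the mean value theorem for certain perturbed square-root phases. For Dirichlet polynomials with bounded coefficients, our first estimate adds nothing to the Guth--Maynard method. Our second estimate improves on \eqref{MVT} for all $\sigma>11/16$ once $T\ge N^{5/4}$, which is a wider range than that of \cite{GM}.

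Our main application is to mean values. For Dirichlet polynomials normalised as in \eqref{defD}, Montgomery \cite{Mo1} originally conjectured that $\int_0^T|D|^p\ll N^\epsilon(N^{p/2}+T)$ for $2\le p\le4$. Bourgain \cite{Bo} disproved this using coefficients supported on a short interval, and the conjecture was then restated for bounded coefficients \cite{Mo2}; see \cite[Section 3]{Gu}. This left open the true size of the mean value in the original normalisation. We determine it, for every $p$, when $T$ is not too large.

\begin{theorem}[Sharp mean value estimate]\label{mean}
Let $\phi$ be admissible, let $p\ge2$ be fixed and let $N\le T\le N^{10/9}$. Then
\[
\sup_{\sum|a_n|^2\le1}\int_0^T|D(t)|^p\dd t=N^{o(1)}\Big(N^{p/2}+T\big(NT^{-1/2}\big)^{p/2-1}\Big).
\]
If $\phi=\log$ and the Lindel\"of hypothesis holds, this is true for $N\le T\le N^{5/4}$.
\end{theorem}

The second term is the size of Bourgain's example. For $T=N^\alpha$ the critical exponent is thus $p=6-4/\alpha$. At this exponent, \eqref{MVT} and \eqref{HMH} give a bound which is too large by a factor $N^{(\alpha-1)^2/\alpha}$. Fu, Guth and Maldague \cite{FGM} obtained $\ell^2\to L^p$ estimates that are essentially sharp over the wider class of generalised Dirichlet sequences. For Dirichlet polynomials themselves, we know of no earlier determination at the critical exponent for any $1<\alpha<2$. We do not settle the problem for the remaining values of $\alpha$, but subdivision gives improved bounds for longer intervals. For example, the next result lowers the classical exponent $1/4$ to $2/9$.

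\begin{corollary}\label{cubic}
For admissible $\phi$ and all $T\ge N$,
\[
\int_0^T|D(t)|^3\dd t\le T^{o(1)}\big(N^{3/2}+TN^{2/9}\big).
\]
\end{corollary}

\subsection{Notation and Conventions}
The integer $N$ is large and $\LL=\log T$. Implied constants, and the constants $c,C>0$, may depend on $\phi$, $p$ and $\epsilon$. The notation $A\lessapprox B$ stands for $A\le T^{o(1)}B$. We put $e(x)=e^{2\pi ix}$ and $\hat f(\xi)=\int f(t)e(-t\xi)\dd t$. The Lebesgue measure of a set $A$ is $|A|$, and $\|x\|$ is the distance from $x$ to $\Z$. A \emph{dyadic interval} has the form $[2^ij,2^i(j+1))$ with $i,j\in\Z$, and a \emph{unit interval} is one with $i=0$.

Conjugating $D$ if necessary, we assume that $\phi'>0$. The admissibility conditions persist on an open interval containing $[1,2]$, and we regard that interval as the domain of $\phi$.

\section{Sketch outline}

This section is heuristic. Suppose that the $L^2$ mass of $D$ on $[0,T]$ is carried by a set $W$ on which $|D|\approx V$, so that $W$ has density $V^{-2}$. Bourgain's example achieves this with $V^2=H:=N/T^{1/2}$, and we want to rule out larger $V$. Cut $[0,T]$ into blocks of length $Q\approx T^{1/2}$. Either $W$ lies in a small proportion of the blocks, or it has density about $V^{-2}$ in each block.

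In the first case we split $D$ into sums over $H$ consecutive integers. As in \cite{Bo,FGM}, each short sum has an essentially periodic modulus, with period $\asymp N$. It can therefore concentrate on the union $B$ of the occupied blocks only along arithmetic progressions which meet $B$ many times. We prove that the progressions meeting $B$ at least $k$ times have measure $\lessapprox|B|^2/k^3$, once $k$ is well above the average. This forces $V^2\lessapprox H$.

In the second case we use duality and Poisson summation. These produce a function $f$ supported on $W$ and oscillatory kernels $k_m$, with $m\ll T/N$, such that $k_m*f$ again concentrates on $W$. As in \cite{GM}, it is essential to keep the phase of $k_m$. We thicken $W$ as far as we can while keeping it sparse, and take a band-limited majorant $F$ of the thickened set. Then
\[
\int F|k_m*f|^2=\iint\overline{f(t)}f(t+y)G(t,y)\dd t\dd y,
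\]
where $G$ depends linearly on $F$. The low frequencies of $F$ contribute little, because $W$ is sparse in every block. On the high frequencies, $F\mapsto G$ is an oscillatory integral operator from one variable to two, and \eqref{adm} is exactly its Carleson--Sj\"olin condition. The resulting $L^4$ bound prevents $G$ from concentrating on the pairs with $t,t+y\in W$. This forces $V^2\lessapprox T^{2/5}$, and $T^{2/5}\le H$ when $T\le N^{10/9}$.

When $\phi=\log$, the average over $m$ factors out of $G$ as a zeta sum, and what remains is a Fourier extension operator. The Lindel\"of hypothesis and a weighted extension estimate then replace $T^{2/5}$ by $N^{3/8}$, which is at most $H$ when $T\le N^{5/4}$.

\section{Reduction to main proposition}

It is convenient to replace the points in Theorem \ref{LV} by unit intervals.

\begin{proposition}\label{main}
Let $\phi$ be admissible and $N\le T\le N^{3/2}$. Let $W\subset[0,T]$ be a union of unit intervals $I$, each satisfying $\|D\|_{L^2(I)}\ge V$. Then the estimates of Theorem \ref{LV} hold, under their respective hypotheses, with $|W|$ in place of $R$.
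\end{proposition}

\begin{proof}[Proof of Theorem \ref{LV} assuming Proposition \ref{main}]
Since $|D|\le N^{1/2}$, we may assume that $NV^{-2}\ge1$ and discard the one possible point in $[\lfloor T\rfloor,T]$. The other points lie in distinct unit intervals $I\subset[0,T]$. For $t\in I$ we have $|D(t)|^2\le\int_I(2|D|^2+|D'|^2)$, so $D$ or $D'$ has $L^2(I)$ norm $\gg V$. For a suitable $C$, the sum $D'/C$ also has the form \eqref{defD}. We apply the proposition to $D$ and to $D'/C$.
\end{proof}

Let $Q$ be the power of two with $T^{1/2}\le Q<2T^{1/2}$. A \emph{block} is a dyadic interval $q=[t_q,t_q+Q)$. Fix $\epsilon>0$ and put
\[
\gamma=T^\epsilon V^{-2}.
\]
We write $W=W_1\cup W_2$, where $W_1$ is the part of $W$ lying in blocks with $|W\cap q|>\gamma Q$ and $W_2$ is the rest. The treatment of both parts uses the Calder\'on--Zygmund stopping time.

\begin{lemma}\label{stop}
Let $A$ be a non-empty finite union of unit intervals and let $0<\delta<1$. Call the maximal dyadic intervals $J$ with $|A\cap J|>\delta|J|$ the \emph{$\delta$-intervals} of $A$. They are disjoint, they cover $A$, and
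\[
\max\big(1,(2\delta)^{-1}\big)\le|J|<|A|/\delta.
\]
If a dyadic interval $K$ contains a $\delta$-interval, then $|A\cap K|\le2\delta|K|$.
\end{lemma}

\begin{proof}
The inequality $|A\cap J|>\delta|J|$ holds for each unit interval of $A$, and it implies $|J|<|A|/\delta$. Hence the maximal intervals exist, cover $A$, and each contain a unit interval of $A$. If $K$ contains one of them, the parent of $K$ fails the inequality, so $|A\cap K|\le2\delta|K|$. Taking $K=J$ gives $1\le2\delta|J|$.
\end{proof}

\section{Counting rich arithmetic progressions}

We identify the progression $P=t+u\Z$ with the pair $(t,u)$, where $0\le t<u$, and use the measure $\mathrm{d}P=\mathrm{d}t\dd u$. For a function $g$ write $\nu_g(P)=\sum_{x\in P}g(x)$, and for a set $B$ write $\nu_B(P)=\#(P\cap B)$.

\begin{proposition}\label{ST}
Let $N\le T$, and let $B\subset[-T,T]$ be a union of unit intervals. If $k\ge C\LL^2(1+|B|/N)$ with $C$ a sufficiently large absolute constant, then
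\[
\big|\{P:\ N\le u\le2N,\ \nu_B(P)\ge k\}\big|\ll\LL^8|B|^2k^{-3}.
\]
Consequently,
\begin{equation}\label{ST2}
\big|\{(t,u)\in B\times[N,2N]:\ \nu_B(t+u\Z)\ge k\}\big|\ll\LL^8|B|^2k^{-2}.
\end{equation}
\end{proposition}

This is a Szemer\'edi--Trotter bound for lines meeting $\Z\times B$. Bounds of this kind for tubes with spacing conditions were proved in \cite{GSW,FGR}. Our proof uses a form of Wolff's two-ends reduction \cite{Wo} and a variance estimate in the spirit of the high--low method of \cite{GSW}.

\begin{lemma}\label{var}
If $g$ is bounded and compactly supported, then
\[
\int_{N/2\le u\le4N}\Big|\nu_g(P)-\frac1u\int g\Big|^2\dd P\ll N\|g\|_2^2.
\]
\end{lemma}

\begin{proof}
By Parseval's identity, the integral over $t$ equals $u^{-1}\sum_{j\ne0}|\hat g(j/u)|^2$. Substitute $\xi=j/u$, so that $\mathrm{d}u/u$ becomes $\mathrm{d}\xi/|\xi|$. Each $\xi$ arises from at most $4N|\xi|$ values of $j$, and Plancherel's theorem completes the proof.
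\end{proof}

\begin{proof}[Proof of Proposition \ref{ST}]
The left side of \eqref{ST2} is the integral of $\nu_B$ over the progressions counted in the first assertion. So \eqref{ST2} follows from that assertion by dyadic summation. We may assume that $k$ is an integer, and we put
\[
j_0=\lceil\log_2(4T)\rceil,\qquad s=\lfloor k/(4j_0)\rfloor,\qquad s_1=s/j_0\asymp k\LL^{-2}.
\]

\textbf{Step 1: two ends.} Let $x_1<\dots<x_k$ be points of $P\cap B$. For $0\le j\le j_0$, the numbers $L_j=x_{k-js}-x_{1+js}$ lie in $[sN,2T]$. Hence $L_{j+1}\ge L_j/2$ for some $j<j_0$. Take the first $s$ and the last $s$ of the points $x_{1+js},\dots,x_{k-js}$, and let $L$ be the power of two with $L/2<L_j\le L$. These two groups are more than $L/4$ apart, and both lie in an interval $I=[iL,(i+2)L)$ with $i\in\Z$.

There are $O(\LL)$ choices of $L$, and $\sum_I|B\cap I|^2\le2|B|^2$ for each of them. We may therefore fix $I$ and put $A=B\cap I$. It suffices to show that the progressions having two such groups in $A$ have measure $\ll\LL|A|^2s_1^{-3}$.

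\textbf{Step 2: choice of scale.} Put $\delta=100|A|/(Ns_1)$, which is less than $1$ by the hypothesis on $k$. The $\delta$-intervals of $A$ have lengths between $1$ and $Ns_1/100\le L/100$. In particular they lie in $I$, and they have at most $j_0$ different lengths. Each of the two groups thus has at least $s_1$ points in $\delta$-intervals of one common length. Let $\ell$ be the larger of the two lengths, and let $A_\ell$ be the part of $A$ covered by $\delta$-intervals of length at most $\ell$. Then
\begin{enumerate}
\item[(a)] there are at least $s_1^2$ pairs $x,y\in P\cap A_\ell$ with $y-x>L/4$;
\item[(b)] at least $s_1$ points of $P$ lie in $\delta$-intervals of length exactly $\ell$.
\end{enumerate}
Fix $\ell$, and let $\mathcal P$ be the set of progressions with $N\le u\le2N$ which satisfy (a) and (b). It remains to prove that $|\mathcal P|\ll|A|^2s_1^{-3}$. Define
\[
g(x)=\ell^{-1}\big|A_\ell\cap[x-20\ell,x+20\ell]\big|.
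\]
We have $\int g\le40|A|$. A dyadic interval of length $\ell$ which meets $A_\ell$ contains a $\delta$-interval, so $g\ll\delta$ by Lemma \ref{stop}.

\textbf{Step 3: double counting.} For $x<y$ and $m\ge1$ let $P(x,y,m)=x+m^{-1}(y-x)\Z$. The substitution $y=x+mu$ shows that, for non-negative $\Theta$,
\begin{equation}\label{cov}
\int\sum_{\substack{x,y\in P\\x<y}}\Theta(x,y,P)\dd P=\sum_{m\ge1}\frac1m\iint_{x<y}\Theta\big(x,y,P(x,y,m)\big)\dd x\dd y.
\end{equation}
Let $K,K'\subset I$ be dyadic intervals of length $\ell$. Call $(K,K',m)$ \emph{occupied} if $P(x,y,m)\in\mathcal P$ for some $x\in K$ and $y\in K'$ with $y-x>L/4$. By (a) and \eqref{cov},
\begin{equation}\label{occ}
s_1^2|\mathcal P|\le\sum_{\text{occupied}}\frac{|A_\ell\cap K||A_\ell\cap K'|}m
\le\sum_{\text{occupied}}\frac1m\int_K\int_{K'}g(x')g(y')\dd y'\dd x'.
\end{equation}
Take an occupied triple, with $x,y$ as in the definition. Let $x'\in K$, $y'\in K'$ and $P'=P(x',y',m)$. Since $\ell\le L/100$, the common difference $u'$ of $P'$ lies in $[0.9N,2.2N]$. A point $(1-\theta)x+\theta y$ of $I$ has $|\theta|,|1-\theta|\le8$, so it moves by at most $16\ell$ when $(x,y)$ is replaced by $(x',y')$. By (b), it follows that $g>\delta$ at $s_1$ or more points of $P'$. Therefore
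\[
\nu_g(P')\ge s_1\delta=\frac{100|A|}N\ge\frac2{u'}\int g.
\]
By \eqref{cov}, the right side of \eqref{occ} is at most the integral of $\nu_g^2$ over the progressions with $N/2\le u\le4N$ for which $\nu_g\ge2u^{-1}\int g$. Lemma \ref{var} bounds this by
\[
O(N\|g\|_2^2)=O(N\delta|A|)=O(|A|^2/s_1).\qedhere
\]
\end{proof}

\section{\texorpdfstring{The contribution of $W_1$}{The contribution of W1}}

\begin{proposition}[$W_1$ bound]\label{W1}
We have $|W_1|\lessapprox NV^{-2}+NT^{1/2}V^{-4}$.
\end{proposition}

\begin{proof}
At the cost of a factor $O(\LL)$, we may replace $W_1$ by the part $W'$ lying in blocks with $w<|W\cap q|\le2w$, for some $w\ge\gamma Q$. Let $B$ be the union of these blocks, and let $q,q'$ range over them. Then
\begin{equation}\label{sizeB}
|B|\le Q|W'|/w\le T^{-\epsilon}V^2|W'|.
\end{equation}
Write $\|g\|_*=\sum_{I\subset W'}\|g\|_{L^2(I)}$, where the sum is over unit intervals. Thus $V|W'|\le\|D\|_*$.

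Put $H=\lceil N/Q\rceil\asymp N/Q$. Divide the integers in $(N,2N]$ into runs $\theta$ of $H$ consecutive integers, the last possibly shorter, and let $n_\theta$ be the first element of $\theta$. Set
\[
\xi_n=\phi(n/N),\qquad\xi_\theta=\xi_{n_\theta},\qquad u_\theta=N/\phi'(n_\theta/N)\asymp N.
\]
Since $\phi'\phi''\ne0$, the $\xi_\theta$ are $\gg1/Q$ apart and the $u_\theta$ are $\gg H$ apart. For $t\in q$ and $n\in\theta$, we have
\[
t\xi_n=t\xi_\theta+\frac{(n-n_\theta)t_q}{u_\theta}+\frac{t-t_q}Qx_n+\frac{t_q}Ty_n,
\]
where $x_n=Q(\xi_n-\xi_\theta)$ and $y_n=T(\xi_n-\xi_\theta-(n-n_\theta)/u_\theta)$ are both $O(1)$. We expand the exponentials of the last two terms in power series and apply the triangle inequality. This gives coefficients $b_n$ with $\sum|b_n|^2\le1$ such that $V|W'|\ll\|\tilde D\|_*$, where
\[
\tilde D(t)=\sum_\theta\alpha_{q,\theta}\,e(t\xi_\theta)\quad(t\in q),\qquad
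\alpha_{q,\theta}=\sum_{n\in\theta}b_n\,e\Big(\frac{(n-n_\theta)t_q}{u_\theta}\Big).
\]

For a set $\mathcal S$ of pairs $(q,\theta)$, let $\tilde D_{\mathcal S}$ be the corresponding part of $\tilde D$. Then
\begin{equation}\label{twob}
\|\tilde D_{\mathcal S}\|_*^2\ll\min\big(Q|W'|,\ w^2\#\mathcal S\big)\sum_{(q,\theta)\in\mathcal S}|\alpha_{q,\theta}|^2.
\end{equation}
The first bound follows from Cauchy--Schwarz and the mean value theorem \cite{MV} on each block. The second follows from $\|\tilde D_{\mathcal S}\|_*\le2w\sum_{\mathcal S}|\alpha_{q,\theta}|$.

We classify the pairs according to the size of
\[
\nu(q,\theta)=\#\{q':\ \|(t_{q'}-t_q)/u_\theta\|\le1/H\}.
\]
For fixed $\theta$, an arc of length $1/H$ in $\R/\Z$ contains at most $k$ of the points $t_q/u_\theta$ with $\nu(q,\theta)\le k$. These points therefore split into $O(k)$ sets which are $1/H$-separated, and the large sieve gives
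\begin{equation}\label{ls}
\sum_{\nu(q,\theta)\le k}|\alpha_{q,\theta}|^2\ll kH.
\end{equation}

Now suppose that $\nu(q,\theta)>k\ge k_0:=\LL^3(1+|B|/N)$. Each $q'$ counted by $\nu(q,\theta)$ satisfies $t_{q'}=t_q+mu_\theta+O(Q)$ for an integer $m\ll T/N$, and each $m$ arises $O(1)$ times. Let $B^+$ be the union of all blocks within distance $CQ$ of $B$, so that $|B^+|\ll|B|$. Since $HT/N\ll Q$, we obtain
\[
\nu_{B^+}(t+u\Z)\gg k\qquad\text{for all }(t,u)\in q\times[u_\theta,u_\theta+cH].
\]
These rectangles are disjoint if $c$ is small, and each has area $\gg N$. We apply \eqref{ST2} to $B^+$ on $O(1)$ dyadic ranges of $u$, and find that
\begin{equation}\label{rich}
\#\{(q,\theta):\ \nu(q,\theta)>k\}\ll\frac{\LL^8|B|^2}{Nk^2}\le\frac{\LL^8Q^2|W'|^2}{w^2Nk^2}.
\end{equation}

For $\mathcal S=\{\nu\le k_0\}$, the first bound in \eqref{twob} together with \eqref{ls} gives
\[
\|\tilde D_{\mathcal S}\|_*^2\ll\LL^3|W'|(N+|B|).
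\]
For $\mathcal S=\{k<\nu\le2k\}$ with $k\ge k_0$, we take the geometric mean of the two bounds in \eqref{twob}. By \eqref{ls} and \eqref{rich},
\[
\|\tilde D_{\mathcal S}\|_*^2\ll\LL^4kH\Big(\frac{Q^3|W'|^3}{Nk^2}\Big)^{1/2}\ll\LL^4(NQ)^{1/2}|W'|^{3/2}.
\]
Summing over the $O(\LL)$ classes and using \eqref{sizeB}, we get
\[
V^2|W'|\ll\LL^{6}\big(N+T^{-\epsilon}V^2|W'|+(NQ|W'|)^{1/2}\big).
\]
The middle term can be absorbed on the left, and the proposition follows.
\end{proof}

\section{\texorpdfstring{The contribution of $W_2$}{The contribution of W2}}\label{secW2}

\begin{proposition}[$W_2$ bound]\label{W2}
For every $0<\delta\le N^{-1/3}$ we have
\[
\Big(\frac{V^2|W_2|}T\Big)^2\lessapprox\Big(\frac NT\Big)^2+\frac\gamma\delta+\Delta,\qquad\text{where }\Delta=\gamma^{3/4}(T\delta)^{1/2}.
\]
If $\phi=\log$ and the Lindel\"of hypothesis holds, we may instead take
\[
\Delta=(N/T)^{1/2}\gamma^{5/6}\big(T\delta+T^{2/3}\big)^{1/2}.
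\]
\end{proposition}

In this section we reduce the proposition to a weighted estimate for a kernel $G$. The left side is $O(1)$ by \eqref{MVT}, so we may assume that $\gamma\le\delta$. We may also assume that $W_2$ is non-empty, which gives $\gamma\ge1/Q$.

\subsection{A band-limited majorant}
Every block meets $W_2$ in measure at most $\gamma Q$. By Lemma \ref{stop}, the $\delta$-intervals of $W_2$ therefore have lengths in $[(2\delta)^{-1},Q)$. For a length $\ell$, let $\mathcal J$ be the family of $\delta$-intervals of that length and let $E$ be the part of $W_2$ which they cover. We choose $\ell$ so that $|E|\gg|W_2|/\LL$. Every interval $I$ then satisfies
\begin{equation}\label{dens}
|E\cap I|\ll\gamma(|I|+Q),\qquad|E\cap I|\ll\delta(|I|+\ell).
\end{equation}
The intervals of $\mathcal J$ have total length at most $|E|/\delta$, and those in any one block have total length at most $\gamma Q/\delta$.

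Fix a Schwartz function $\psi\ge0$ such that $\psi\ge1$ on $[0,1]$ and $\hat\psi$ is supported in $[-1,1]$. Writing $t_J$ for the left endpoint of $J$, put
\[
F(t)=\sum_{J\in\mathcal J}\psi\Big(\frac{t-t_J}\ell\Big).
\]
Then $\mathbf 1_E\le F\ll1$ and $\int F\ll|E|/\delta$. Moreover $\int_qF\ll\gamma Q/\delta$ for every block $q$.

Let $\chi_0$ be a smooth even function which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $r$ run over the powers of two with $\ell\le r<Q$. We write $F=F_0+\sum_rF_r$, where
\[
\hat F_0(\zeta)=\chi_0(Q\zeta)\hat F(\zeta),\qquad\hat F_r(\zeta)=\big(\chi_0(r\zeta)-\chi_0(2r\zeta)\big)\hat F(\zeta).
\]
Thus $\hat F_r$ is supported where $\frac12\le r|\zeta|\le2$, and the bounds for $F$ give
\begin{equation}\label{Fb}
\|F_0\|_\infty\ll\gamma/\delta,\qquad\|F_r\|_1+\|F_r\|_2^2+\|F_r\|_4^4\ll|E|/\delta.
\end{equation}

\subsection{Duality and Poisson summation}
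Let $f=D/\|D\|_{L^2(I)}$ on each unit interval $I\subset E$, and let $f=0$ elsewhere. Then $\|f\|_2^2=|E|$ and
\[
V|E|\le\int D\bar f=\sum_na_n\overline{\hat f(\phi(n/N))}.
\]
Let $\omega\ge0$ be smooth, equal to $1$ on $[1,2]$ and compactly supported in the domain of $\phi$. Put $\chi(\xi)=\omega(h(\xi))h'(\xi)$. Cauchy--Schwarz and Poisson summation give
\[
V^2|E|^2\le\sum_n\omega(n/N)|\hat f(\phi(n/N))|^2=N\sum_{m\in\Z}S_m,
\]
where
\[
S_m=\int\chi(\xi)e(mNh(\xi))|\hat f(\xi)|^2\dd\xi=\int(k_m*f)\bar f,\qquad
k_m(s)=\int\chi(\xi)e\big(mNh(\xi)+s\xi\big)\dd\xi.
\]
We have $S_0\ll|E|$ and $S_{-m}=\overline{S_m}$. If $m>CT/N$ and $|s|\le T$, integration by parts gives $k_m(s)\ll(mN)^{-100}$, so these $m$ are negligible.

Let $M$ run over the powers of two in $[1,CT/N]$, and write $\tau=MN/T\ll1$. Fix a smooth $\varpi\ge0$ which equals $1$ on $[1,2]$ and is supported in $[\frac12,3]$. Since $F\ge\mathbf 1_E$, we have $|S_m|^2\le|E|\int F|k_m*f|^2$. Cauchy--Schwarz over $M\le m<2M$ now gives
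\begin{equation}\label{dual}
\frac{V^2|E|}T\ll\frac NT+\sum_M\tau\mu_M^{1/2},\qquad
\mu_M=\frac1{M|E|}\sum_m\varpi\Big(\frac mM\Big)\int F|k_m*f|^2.
\end{equation}
By \eqref{Fb} and Plancherel's theorem, $F_0$ contributes $O(\gamma/\delta)$ to $\mu_M$.

\subsection{\texorpdfstring{The kernel $G$}{The kernel G}}
Fix $M$ and $r$, and let $\mu_{M,r}$ be the contribution of $F_r$ to $\mu_M$. Put
\begin{equation}\label{YZ}
Z=T/r,\qquad Y=MN/r=\tau Z.
\end{equation}
Then $Q\ll Z\ll T\delta$. Since $T\le N^{3/2}$, we also have $Y\ge N/Q\gg T^{1/6}$. Expanding the square, we find that
\[
|E|\mu_{M,r}=\iint\overline{f(t)}f(t+y)G(t,y)\dd t\dd y,
\]
where
\begin{equation}\label{Gphys}
G=\frac1M\sum_m\varpi\Big(\frac mM\Big)G_m,\qquad G_m(t,y)=\int F_r(t+s)\overline{k_m(s)}k_m(s-y)\dd s.
\end{equation}
Equivalently, $G(t,y)=\int\hat F_r(\zeta)\Gamma(\zeta,y)e(t\zeta)\dd\zeta$, with
\begin{equation}\label{Gam}
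\Gamma(\zeta,y)=\frac1M\sum_m\varpi\Big(\frac mM\Big)\int\chi(\xi)\chi(\xi+\zeta)\,e\Big(mN\big(h(\xi)-h(\xi+\zeta)\big)-y\xi\Big)\dd\xi.
\end{equation}
Since $h''\ne0$, the derivative of $mN(h(\xi)-h(\xi+\zeta))$ in $\xi$ has absolute value $\asymp Y$, and its higher derivatives are $O(Y)$. Hence $\Gamma(\zeta,y)\ll_j(Y+|y|)^{-j}$ for every $j$ unless $y$ lies in
\[
\mathcal Y=\{y:\ Y/C\le|y|\le CY\}.
\]
The values $y\notin\mathcal Y$ thus contribute $O(T^{-100})$. For the others, \eqref{dens} gives
\[
\int_{\mathcal Y}\int|f(t)|^2|f(t+y)|^2\dd t\dd y\ll\gamma Z|E|.
\]

The Fourier transform of $G(\cdot,y)$ is supported in $[-2/r,2/r]$. Therefore $|G|^2\ll|G|^2*\Lambda_r$, where the convolution is in $t$ and $\Lambda_r(t)=r^{-1}(1+|t|/r)^{-1000}$. Define
\[
\rho(t,y)=\mathbf 1_{\mathcal Y}(y)\int\Lambda_r(t-s)\mathbf 1_E(s)\mathbf 1_E(s+y)\dd s,\qquad
\mathcal I=\iint\rho\,|G|^2\dd t\dd y.
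\]
Cauchy--Schwarz now yields
\begin{equation}\label{mur}
|\mu_{M,r}|\ll\big(\gamma Z\mathcal I/|E|\big)^{1/2}+T^{-100}.
\end{equation}
Since $r\ge\ell$, the bounds \eqref{dens} also show that
\begin{equation}\label{rho}
\rho\ll\delta,\qquad\iint\rho\ll\gamma Z|E|.
\end{equation}

\section{\texorpdfstring{Weighted bounds for $G$}{Weighted bounds for G}}

We keep the notation of Section \ref{secW2}.

\subsection{General phases}
We use H\"ormander's form of the theorem of Carleson and Sj\"olin.

\begin{theorem}[H\"ormander, \cite{Ho}]\label{Hor}
Let $a\in C_c^\infty(\R^2\times\R)$ and let $\Phi(x,z)$ be real and smooth. Suppose that $\det(\partial_z\nabla_x\Phi,\partial_z^2\nabla_x\Phi)\ne0$ on the support of $a$. Then for $\lambda\ge2$ and every $\eta>0$,
\[
\Big\|\int e(\lambda\Phi(x,z))a(x,z)g(z)\dd z\Big\|_{L^4(\R^2)}\ll_\eta\lambda^{-1/2+\eta}\|g\|_{L^4(\R)}.
\]
\end{theorem}

The constant depends on $a$ and $\Phi$ only through the size of the support, bounds for finitely many derivatives, and a lower bound for the determinant.

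\begin{lemma}\label{Igen}
We have $\mathcal I\lessapprox(\gamma/\tau)^{1/2}|E|$.
\end{lemma}

\begin{proof}
It suffices to show that, for each $m\asymp M$,
\begin{equation}\label{L4}
\int_{\mathcal Y}\int|G_m(t,y)|^4\dd t\dd y\lessapprox Y^{-1}\|F_r\|_4^4.
\end{equation}
Indeed, Minkowski's inequality then gives the same bound for $G$. By Cauchy--Schwarz, \eqref{Fb} and \eqref{rho}, it follows that
\[
\mathcal I\lessapprox(\delta\gamma Z|E|)^{1/2}\Big(\frac{|E|}{\delta Y}\Big)^{1/2}=(\gamma/\tau)^{1/2}|E|.
\]

Put $X=mN$. Define $\xi(z)$ by $h'(\xi(z))=-z$, and let $\Psi(z)=h(\xi(z))+z\xi(z)$. The method of stationary phase gives
\[
k_m(Xz)=X^{-1/2}b(z)e(X\Psi(z))+O\big(X^{-100}(1+|z|)^{-100}\big).
\]
Here $b$ is supported in a fixed compact subinterval of the domain of $\Psi$, and its derivatives are bounded uniformly in $X$. By Young's inequality, the error term contributes $O(X^{-90}\|F_r\|_4)$ to $\|G_m(\cdot,y)\|_4$, which is acceptable.

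Let $\lambda=X/r\asymp Y$. In \eqref{Gphys} we substitute $t=Xx_1$, $y=\lambda x_2$ and $t+s=Xz$, so that $|x_2|\asymp1$. The main term becomes
\[
\int e(\lambda\Phi(x,z))\,\overline{b(z-x_1)}\,b(z-x_1-x_2/r)\,F_r(Xz)\dd z,
\]
where
\[
\Phi(x,z)=r\big(\Psi(z-x_1-x_2/r)-\Psi(z-x_1)\big)=-x_2\Psi'(z-x_1)+O(1/r).
\]
Every derivative of the last error term is also $O(1/r)$. Write $v=1/h''$, and evaluate $v$ and its derivatives at $\xi(z)$. Since $\Psi'(z)=\xi(z)$ and $\xi'(z)=-v$, we have
\[
\Psi''=-v,\qquad\Psi'''=vv',\qquad\Psi''''=-v(v'^2+vv'').
\]
Evaluating these at $z-x_1$, we obtain
\[
\det(\partial_z\nabla_x\Phi,\partial_z^2\nabla_x\Phi)=x_2\big(\Psi''\Psi''''-\Psi'''^2\big)+O(1/r)=x_2v^3v''+O(1/r).
\]
This is bounded away from zero, by \eqref{adm} and because $r\ge(2\delta)^{-1}\ge N^{1/3}/2$.

We insert a smooth partition of unity in $x_1$ at the unit scale, together with a cutoff in $x_2$, and apply Theorem \ref{Hor} to each piece. The constants are uniform, because the phase and amplitude depend on $x_1$ and $z$ only through $z-x_1$. Each piece involves only $z=x_1+O(1)$, so we may sum the fourth powers. The left side of \eqref{L4} is therefore
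\[
\lessapprox X\lambda\cdot\lambda^{-2}\int|F_r(Xz)|^4\dd z=\lambda^{-1}\|F_r\|_4^4.\qedhere
\]
\end{proof}

\subsection{The logarithmic phase}
For a smooth function $\kappa$ with $\kappa''\ne0$ on a compact interval, and $g$ supported on that interval, write
\[
\mathcal Eg(x,y)=\int g(z)e\big(xz+y\kappa(z)\big)\dd z.
\]

\begin{theorem}[Carbery--Iliopoulou--Wang, {\cite[Theorem 1.2]{CIW}}]\label{CIW}
For every $\eta>0$, every $L\ge1$ and every weight $w\ge0$ on $\R^2$,
\[
\iint_{x^2+y^2\le L^2}|\mathcal Eg|^2w\ll_\eta L^\eta\sup_{\mathcal T}\Big(\iint_{\mathcal T}w^{3/2}\Big)^{2/3}\|g\|_2^2,
\]
where $\mathcal T$ runs over the rectangles of dimensions $L^{1/2}\times L$, in any orientation.
\end{theorem}

As with the refined decoupling inequality \cite{GIOW} from which this theorem is deduced, the constant is uniform under small smooth perturbations of $\kappa$.

\begin{lemma}\label{Ilog}
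If $\phi=\log$ and the Lindel\"of hypothesis holds, then
\[
\mathcal I\lessapprox\frac{|E|}{MY}\,\gamma^{2/3}\big(Z+T^{2/3}\big).
\]
\end{lemma}

\begin{proof}
We treat the positive and negative frequencies of $F_r$ separately, and let $\pm$ denote the sign of $\zeta$. Put $z=r\zeta\in\pm[\frac12,2]$ and
\[
\kappa(z)=\log\big|r(e^{z/r}-1)\big|.
\]
The difference $\kappa(z)-\log|z|$ and all its derivatives are $O(1/r)$, so Theorem \ref{CIW} applies uniformly in $r$.

We have $h(\xi)=e^\xi$. In \eqref{Gam} substitute $\xi=v-\log(m/M)-\kappa(z)$, which gives
\[
mN\big(h(\xi)-h(\xi+\zeta)\big)=\mp Ye^v.
\]
The variable $v$ stays in a fixed compact interval, and we insert a smooth compactly supported $\chi_1(v)$ equal to $1$ there. By Fourier inversion,
\[
\chi(\xi)\chi(\xi+\zeta)=\int\Xi(s,\zeta)e(s\xi)\dd s,\qquad\Xi(s,\zeta)\ll(1+|s|)^{-2}.
\]
It follows that
\[
\Gamma(\zeta,y)=\int\Xi(s,\zeta)\,e\big((y-s)\kappa(z)\big)A_1(y-s)A_2(y-s)\dd s,
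\]
where
\[
A_1(y)=\frac1M\sum_m\varpi\Big(\frac mM\Big)\Big(\frac mM\Big)^{2\pi iy},\qquad
A_2(y)=\int\chi_1(v)e(\mp Ye^v-yv)\dd v.
\]
We always have $A_1\ll1$, and $A_2\ll Y^{-1/2}$ by the second derivative test. Unless $|y|\asymp Y$, we have $A_2(y)\ll_jY^{-j}$ for every $j$. If $|y|\asymp Y$, we apply Mellin inversion to $\varpi$ and move the contour to the critical line. The pole of the zeta function contributes $O_j(Y^{-j})$, and the Lindel\"of hypothesis gives $A_1(y)\lessapprox M^{-1/2}$. Hence $A_1A_2\lessapprox(MY)^{-1/2}$ on the whole real line, and
\begin{equation}\label{GE}
|G(rx,y)|\lessapprox(MY)^{-1/2}\int|\mathcal Eg_s(x,y)|\dd s.
\end{equation}
Here $g_s(z)=r^{-1}\hat F_r(z/r)\Xi(s,z/r)e(-s\kappa(z))$, and \eqref{Fb} gives
\begin{equation}\label{gs}
\|g_s\|_2\ll(1+|s|)^{-2}\Big(\frac{|E|}{r\delta}\Big)^{1/2}.
\end{equation}

Take $w(x,y)=\rho(rx,y)$ and $L=CZ$. Outside the disc of radius $L$ we have $w\ll Z^{-900}\mathbf 1_{\mathcal Y}(y)$, so that region is negligible by Plancherel's theorem in $x$.

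Consider an axis-parallel square of side $Z^{1/2}$. On it, $t=rx$ ranges over an interval of length $rZ^{1/2}=(rT)^{1/2}\ge Q$. We integrate first in $y$ using the second bound in \eqref{dens}, and then in $t$ using the first. This shows that the integral of $w$ over the square is
\[
\ll r^{-1}\cdot\gamma rZ^{1/2}\cdot\delta(Z^{1/2}+r).
\]
Each rectangle $\mathcal T$ is covered by $O(Z^{1/2})$ such squares, and $w\ll\delta$. Since $rZ=T$, we get
\[
\Big(\iint_{\mathcal T}w^{3/2}\Big)^{2/3}\ll\big(\delta^{3/2}\gamma(Z^{3/2}+T)\big)^{2/3}\ll\delta\gamma^{2/3}\big(Z+T^{2/3}\big).
\]
By \eqref{GE}, Minkowski's inequality, Theorem \ref{CIW} and \eqref{gs}, we conclude that
\[
\mathcal I=r\iint w(x,y)|G(rx,y)|^2\dd x\dd y\lessapprox\frac r{MY}\cdot\delta\gamma^{2/3}\big(Z+T^{2/3}\big)\cdot\frac{|E|}{r\delta}.\qedhere
\]
\end{proof}

\section{\texorpdfstring{$W_2$ bound and proof of main proposition}{W2 bound and proof of main proposition}}

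\begin{proof}[Proof of Proposition \ref{W2}]
Inserting Lemma \ref{Igen} into \eqref{mur} gives
\[
|\mu_{M,r}|\lessapprox\tau^{-1/4}\gamma^{3/4}Z^{1/2}.
\]
By \eqref{YZ} we have $Z/(MY)=N/(T\tau^2)$, so Lemma \ref{Ilog}, when it applies, gives
\[
|\mu_{M,r}|\lessapprox\tau^{-1}(N/T)^{1/2}\gamma^{5/6}\big(Z+T^{2/3}\big)^{1/2}.
\]
Recall that $\tau\ll1$ and $Z\ll T\delta$. Summing over $r$ and adding the contribution of $F_0$, we obtain $\tau^2\mu_M\lessapprox\gamma/\delta+\Delta$ in both cases. The result follows from \eqref{dual}, because $|W_2|\ll\LL|E|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
If $\gamma\ge1$, then $|W|\le T\le T^{2\epsilon}NT^{1/2}V^{-4}$. Suppose that $\gamma<1$. Proposition \ref{W1} handles $W_1$. For $W_2$, we take $\delta=\gamma^{1/6}T^{-1/3}$ in the first part of Proposition \ref{W2}, which gives
\[
\frac{V^2|W_2|}T\lessapprox\frac NT+T^{1/6}\gamma^{5/12}.
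\]
In the second part we take $\delta=\gamma^{1/9}N^{-1/3}$, which gives
\[
\frac{V^2|W_2|}T\lessapprox\frac NT+N^{1/6}\gamma^{4/9}+N^{1/4}T^{-1/12}\gamma^{5/12}.
\]
Since $\gamma=T^\epsilon V^{-2}$ and $\epsilon>0$ is arbitrary, these are the required estimates.
\end{proof}

\section{Application to mean values}

\subsection{The upper bound in Theorem \ref{mean}}
Put $H=NT^{-1/2}$, and suppose first that $2\le p\le14/5$. By \eqref{MVT}, the set where $|D|\le H^{1/2}$ contributes $O(TH^{p/2-1})$.

For $H^{1/2}\le V\le N^{1/2}$, the set where $|D|\ge V$ has measure at most twice the size of a maximal $1$-separated subset. We bound this by Theorem \ref{LV}, multiply by $V^p$, and sum over dyadic $V$. The term $NV^{-2}$ contributes $\lessapprox N^{p/2}$. Every other term is a multiple of $V^{-b}$ with $b\ge17/6>p$, so its contribution is largest at $V=H^{1/2}$. It is therefore enough to check that each such term is at most $T/H$ at that point. We have
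\begin{align*}
NT^{1/2}H^{-2}&=T/H,\\
T^{7/6}H^{-17/12}&\le T/H\quad\text{if }T\le N^{10/9},\\
TN^{1/6}H^{-13/9}&\le T/H\quad\text{if }T\le N^{5/4},\\
T^{11/12}N^{1/4}H^{-17/12}&\le T/H\quad\text{if }T\le N^{4/3}.
\end{align*}
This proves both upper bounds for $p\le14/5$.

At $p=14/5$ the bound is $\lessapprox N^{p/2}$, since $TH^{2/5}\le N^{7/5}$ for $T\le N^{5/4}$. All larger $p$ now follow from $|D|\le N^{1/2}$.

\subsection{The lower bound in Theorem \ref{mean}}
If $a_n=N^{-1/2}$ for all $n$, then $|D(t)|\gg N^{1/2}$ for $0\le t\le c$. This gives the term $N^{p/2}$.

For the other term we use Bourgain's example \cite{Bo}. Put $H_0=\lfloor cH\rfloor$ and $u=N/\phi'(1)$. Let $a_{N+j}=H_0^{-1/2}$ for $1\le j\le H_0$, and let the other coefficients vanish. For $0\le t\le T$,
\[
t\phi(1+j/N)=t\phi(1)+jt/u+O(c^2).
\]
If $c$ is small, it follows that $|D(t)|\gg H^{1/2}$ whenever $\|t/u\|\le1/H$. These $t$ form a set of measure $\gg T/H$, so $\int_0^T|D|^p\gg TH^{p/2-1}$. This completes the proof of Theorem \ref{mean}. \qed

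\subsection{Proof of Corollary \ref{cubic}}
The set where $|D|\le N^{2/9}$ contributes $O(TN^{2/9})$ by \eqref{MVT}. For $V\ge N^{5/18}$, the estimate \eqref{HMH} gives $RV^3\lessapprox N^{3/2}+TN^{1/6}$.

For $N^{2/9}\le V\le N^{5/18}$, we divide $[0,T]$ into intervals of length $T_0=N^{4/3}V^{-1}$, which lies in $[N,N^{10/9}]$. A translation in $t$ changes only the arguments of the $a_n$, so Theorem \ref{LV} applies on each interval. Each of its three terms is at most $T_0N^{2/9}V^{-3}$, and hence $RV^3\lessapprox(T+T_0)N^{2/9}$. Summing over dyadic $V$ proves the corollary. \qed

\begin{remark}
The restriction on $T$ in Theorem \ref{mean} comes from $W_2$. The worst case for our argument is a set of density $1/H$ which is spread evenly over the blocks. For $\phi=\log$, replacing $\gamma^{2/3}$ by $\gamma$ in Lemma \ref{Ilog} would extend the range to $T\le N^{4/3}$, but we cannot prove such a bound. For Dirichlet polynomials the formula of Theorem \ref{mean} also holds at $T=N^2$, by the fourth moment estimate, and it seems reasonable to expect it throughout $N\le T\le N^2$.
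\end{remark}

\end{document}
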